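\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Etop}{\mathrm{Ent}_{\mathrm{top}}}
\newcommand{\ELiou}{\mathrm{Ent}_{\mathrm{Liou}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}

\title[Quantitative entropy rigidity]{Quantitative entropy rigidity for metrics without conjugate points near locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

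\begin{document}
\begin{abstract}
Let $(M,g_0)$ be a closed negatively curved locally symmetric manifold of dimension $n\geq3$, of any type. Let $g$ be a metric without conjugate points, of the same volume, whose topological entropy is close to that of $g_0$. We prove that the gap between the topological and Liouville entropies of $g$ is at least $c_n(\Etop(g)-\Etop(g_0))$, and that it controls the squared $L^2$-distance from $g$ to a pullback of $g_0$. In particular, Katok's entropy rigidity holds for metrics without conjugate points in a $C^0$-neighborhood of $g_0$, with no assumption on the curvature. As a consequence, we prove Humbert's solenoidal injectivity conjecture for quaternionic and octonionic hyperbolic metrics.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the problem}
For a smooth closed connected Riemannian manifold $(N,g)$, let $\Etop(g)$ be the topological entropy of the geodesic flow and $\ELiou(g)$ its entropy with respect to the normalized Liouville measure. By the variational principle, the \emph{entropy gap}
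$$\Phi(g):=\Etop(g)-\ELiou(g)$$
is nonnegative. Katok \cite{Ka} conjectured that, in negative curvature, it vanishes only for locally symmetric metrics. We ask how large the gap must be when $g$ is not locally symmetric, and whether negative curvature is needed.

Throughout, $(M^n,g_0)$ is a closed connected negatively curved locally symmetric manifold with $n\geq3$, scaled so that its largest sectional curvature is $-1$. It may be real, complex, quaternionic or octonionic hyperbolic. Our main result is the following.

\begin{theo}[Entropy gap inequality]\label{main}
There exist $c_n>0$, depending only on $n$, and $\eps_0>0$, depending on $M$, with the following property. Let $(N^n,g)$ be a closed manifold without conjugate points, homotopy equivalent to $M$, such that
\begin{equation}\label{hyp}
\Vol_g(N)=\Vol_{g_0}(M),\qquad \Etop(g)\leq(1+\eps_0)\Etop(g_0).
\end{equation}
Then
\begin{equation}\label{gap}
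\Etop(g)-\ELiou(g)\geq c_n\big(\Etop(g)-\Etop(g_0)\big).
\end{equation}
In particular, $\Etop(g)=\ELiou(g)$ if and only if $g$ is isometric to $g_0$.
\end{theo}

The right-hand side of \eqref{gap} is positive unless $g$ is isometric to $g_0$, by the minimal entropy theorem of Besson, Courtois and Gallot \cite{BCG}, completed in the octonionic case by Ruan \cite{Ru}. No sign or bound on the curvature of $g$ is assumed. Up to scaling, \eqref{hyp} holds for every metric without conjugate points which is $C^0$-close to $g_0$, since topological and volume entropy agree for such metrics. Hence:

\begin{coro}\label{C0}
There is a $C^0$-neighborhood $\mathcal U$ of $g_0$ such that a metric $g\in\mathcal U$ without conjugate points satisfies $\Etop(g)=\ELiou(g)$ if and only if it is homothetic to $g_0$.
\end{coro}

Every such neighborhood contains metrics without conjugate points whose curvature is positive somewhere. Indeed, by Riccati comparison, a $C^2$-bounded perturbation supported in a small enough ball creates no conjugate points (compare \cite{Gul}).

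\subsection{Existing results}
Katok \cite{Ka} proved his conjecture for surfaces and in the conformal class of a locally symmetric metric. For surfaces his inequalities give \eqref{gap} with constant $1$. Flaminio \cite{Fla} showed that the Hessian of $\Phi$ at a real hyperbolic metric is positive, modulo diffeomorphisms and scaling. He also found hyperbolic $3$-manifolds which do not locally maximize $\ELiou$ at fixed volume, so that the constant $1$ is impossible when $n=3$.

Humbert \cite{Hum} proved rigidity, with a stability estimate, in a $C^{3n/2+7}$-neighborhood of a real or complex hyperbolic metric. In the quaternionic and octonionic cases his estimate holds only orthogonally to a finite-dimensional kernel, which he conjectured to be trivial \cite[Conjecture 3]{Hum}.

A recent preprint of OpenAI \cite{OAI} gives a proof of Katok's conjecture for all strictly negatively curved metrics, by showing that $\Phi=0$ forces the Anosov splitting to be smooth. That theorem is global but qualitative. It gives no lower bound on $\Phi$, no information on its Hessian, and no statement outside negative curvature. Our proofs are independent of it.

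Finally, the stability of the minimal entropy theorem has been studied under a Ricci curvature bound in \cite{BBCG}, in a smooth neighborhood of $g_0$ in \cite{GKL}, and qualitatively for arbitrary metrics by Song \cite{So}.

\subsection{Stability near locally symmetric metrics}
The gap also controls the metric itself.

\begin{theo}[Stability]\label{stab}
Under the assumptions of Theorem \ref{main}, every homotopy equivalence $N\to M$ is homotopic to a $C^1$ map $F$ such that
$$\frac1{\Vol_g(N)}\int_N\Big(|F^*g_0-g|_g^2+|\tr_g(F^*g_0-g)|\Big)d\vol_g\leq C_n\big(\Etop(g)-\Etop(g_0)\big)\leq\frac{C_n}{c_n}\Phi(g).$$
\end{theo}

Below, $L^2$-norms on $M$ and $SM$ are taken with respect to probability measures.

\begin{theo}[Uniform positivity of the Hessian]\label{hess}
There is $c_n'>0$, depending only on $n$, such that every smooth divergence-free symmetric $2$-tensor $S$ on $M$ with $\int_M\tr S=0$ satisfies
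$$\frac{d^2}{dt^2}\Big|_{t=0}\Phi(g_0+tS)\geq c_n'\|S\|_{L^2}^2 .$$
\end{theo}

The proof shows that along these paths, normalized in volume, both sides of \eqref{gap} have exact order $t^2$ when $S\neq 0$. Thus the power $1$ in \eqref{gap} cannot be lowered.

\begin{coro}[Solenoidal injectivity]\label{sol}
Conjecture 3 of \cite{Hum} holds. Consequently, for all four types of $g_0$, there are $k\in\mathbb N$, $C>0$ and a $C^k$-neighborhood of $g_0$ in which every metric $g$ with the volume of $g_0$ satisfies
$$\|\phi_g^*g-g_0\|_{H^{3/2}}^2\leq C\,\Phi(g),$$
where $\phi_g$ is the diffeomorphism close to the identity making $\phi_g^*g$ divergence-free.
\end{coro}

One would like to drop the entropy bound in \eqref{hyp}. We have not been able to do so, and our $\eps_0$ is not effective. If one grants \cite{OAI}, then Theorem \ref{main}, Mostow rigidity and the continuity of $\Phi$ give \eqref{gap} on every $C^\infty$-compact set of negatively curved metrics on $M$ of the same volume as $g_0$, with a constant depending on the set.

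\subsection{Strategy of the proof}
A Taylor expansion of $\Phi$ is not available under \eqref{hyp}. We use instead an inequality going back to Katok \cite{Ka} (see also \cite{Kni}): $\ELiou(g)$ is bounded in terms of the entropy of any metric $g'$ on $M$ and the energy of any homotopy equivalence $(N,g)\to(M,g')$. We apply it to the barycenter map $F$ of \cite{BCG}, whose energy satisfies an exact pointwise identity.

This identity is not enough for $g'=g_0$. We therefore blow up a sequence of metrics approaching minimal entropy, in the spirit of \cite{FJM}. An approximate Codazzi equation provides the necessary compactness, and the limit is an $L^2$ tensor $S$. We then take $g'$ close to $g_0+\frac{10}{11}\eps S$, where $\eps$ is the scale of the blow-up. The resulting quadratic form is positive for a pointwise algebraic reason, which is the same in all four geometries.

The energy does not detect the orientation of $dF$, so folds of $F$ need a separate argument. It rests on a version of Allard's constancy lemma \cite{All,DR}.

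\section{Preliminaries}
We identify vectors with covectors, set $(a\otimes b)w=\langle b,w\rangle a$, and use the Hilbert--Schmidt norm on linear maps. The letters $c,C$ denote positive constants depending only on $n$. A subscript $M$ allows dependence on $M$.

Write $M=\Gamma\backslash\widetilde M$, and let $G$ be the identity component of the isometry group of $\widetilde M$. Passing to corresponding finite covers of $M$ and $N$, we assume $\Gamma\subset G$, and we orient both manifolds compatibly. This changes neither the entropies nor the ratio of the volumes. The map $F$ constructed below is equivariant under the original fundamental groups.

\subsection{Locally symmetric spaces}
For a unit vector $v$, the Jacobi operator on $v^\perp$ has eigenvalue $-4$ with multiplicity $d\in\{0,1,3,7\}$ and eigenvalue $-1$ with multiplicity $n-1-d\geq2$. We have
$$h:=\Etop(g_0)=n-1+d\geq2(d+1).$$
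The projection onto the $(-4)$-eigenspace is a quadratic polynomial in $v$. We write it as $\Psi(v\otimes v)$, where $\Psi$ is a linear map on symmetric endomorphisms. Then $\Psi$ preserves positivity, $\tr\Psi(B)=d\tr B$, and $\Psi(I)=dI$ because the isotropy representation is irreducible. For trace-free symmetric $B$, put $\Lambda B:=(\Psi(B)-B)/h$.

\begin{lemm}\label{Lam}
One has $|\Lambda B|\leq\frac12|B|$.
\end{lemm}
\begin{proof}
Suppose $d>0$, and let $(e_i)$ and $(f_j)$ be orthonormal eigenbases of $B$ and $\Psi(B)$. The matrix $d^{-1}\langle\Psi(e_i\otimes e_i)f_j,f_j\rangle$ is doubly stochastic, and it sends the eigenvalues of $B$ to those of $\Psi(B)/d$. By convexity, $|\Psi(B)|\leq d|B|$, which also holds for $d=0$. Hence $|\Lambda B|\leq(d+1)|B|/h$.
\end{proof}

We identify $S\widetilde M$ with $\widetilde M\times\partial\widetilde M$, letting $v=v(y,\theta)$ be the unit vector at $y$ pointing to $\theta$. The \emph{leaves} $\widetilde M\times\{\theta\}$ form the weak stable foliation, which is smooth. Derivatives in $y$ are always taken at fixed $\theta$. A leafwise vector field or $1$-form is a map $Y$ on $SM$ with $Y(y,v)\in T_yM$.

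Let $dy$ be the normalized volume of $M$, $dv$ the uniform probability on a fiber, and $d\mu=dv\,dy$ the Liouville measure. Then $dv=P(y,\theta)d\theta$, where $P$ is the Poisson kernel, and
\begin{equation}\label{poisson}
\nabla P=hPv,\qquad\nabla v=-U(v),\qquad\nabla^2P=hPA(v).
\end{equation}
Here $U(v)=I-v\otimes v+\Psi(v\otimes v)$ is the Hessian of the Busemann function, and $A(v)=h\,v\otimes v-U(v)$. With $\beta=n\,v\otimes v-I$, these can be written
\begin{equation}\label{UA}
U(v)=\tfrac hn(I+\Lambda\beta),\qquad A(v)=\tfrac hn(\beta-\Lambda\beta).
\end{equation}
For a leafwise vector field we set $\delta Y:=\dv Y+h\langle Y,v\rangle=P^{-1}\dv(PY)$.

We shall use the determinant inequality of \cite[Appendix B]{BCG} and \cite{Ru}. If $\sigma$ is a probability measure on $S_y\widetilde M$ in the Lebesgue class and $n\int v\otimes v\,d\sigma=I+B$, then
\begin{equation}\label{det}
\frac{\det(I+B)^{1/2}}{\det(I+\Lambda B)}\leq1-c|B|^2 .
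\end{equation}

\subsection{Metrics without conjugate points}
Let $(N,g)$ be closed and without conjugate points. We recall three facts.
\begin{itemize}
\item $\Etop(g)$ equals the volume entropy of $g$ \cite{FM}.
\item For $w\in SN$, the shape operators at $\gamma_w(0)$ of the spheres centered at $\gamma_w(-t)$ decrease, as $t\to\infty$, to a bounded operator $U^+(w)$. Moreover $\ELiou(g)=\int\tr U^+d\mu_g$, where $\mu_g$ is the Liouville probability \cite{FM}.
\item Balls of radius $r$ in $\widetilde N$ have volume at least $cr^n$ \cite[Proposition 14]{Cr}.
\end{itemize}

\begin{lemm}[Katok's inequality]\label{katok}
Let $g'$ be a negatively curved metric on $M$ and $f:N\to M$ a $C^1$ homotopy equivalence. Then
$$\ELiou(g)^2\leq\frac{\Etop(g')^2}{\Vol_g(N)}\int_N\frac1n|df|_{g,g'}^2\,d\vol_g .$$
\end{lemm}
\begin{proof}
Let $s>\Etop(g')$. As $f$ is an isomorphism on fundamental groups, comparison with the Poincar\'e series of $\Gamma$ shows that $\int_{\widetilde N}e^{-sd_{g'}(\tilde fx,\tilde fz)}dz$ is bounded uniformly in $x$. Let $j(w,t)$ be the volume density in polar coordinates, and put $D(w,t)=d_{g'}(\tilde f\gamma_w(0),\tilde f\gamma_w(t))$. Since $\exp_x$ is a diffeomorphism onto $\widetilde N$,
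$$\int_0^\infty\!\!\int_{SN}e^{-sD}j\,d\mu_g\,dt<\infty .$$
So the inner integral is at most $1$ for arbitrarily large $t$. For such $t$, Jensen's inequality and the invariance of $\mu_g$ give
$$\int\log j(w,t)\,d\mu_g\leq s\int D(w,t)\,d\mu_g\leq st\int|df(w)|_{g'}d\mu_g .$$
On the other hand $\partial_t\log j(w,t)\geq\tr U^+(\dot\gamma_w(t))$, so the left-hand side is at least $t\,\ELiou(g)-O(1)$. Let $t\to\infty$ and $s\to\Etop(g')$, then apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The barycenter map}\label{bary}
Fix a homotopy equivalence $f:N\to M$. From now until Subsection \ref{concl}, we scale $g$ so that
\begin{equation}\label{scale}
\Etop(g)<h,\qquad\text{and write}\qquad\Vol_g(N)=(1+\eta)\Vol_{g_0}(M).
\end{equation}
By the minimal entropy theorem, $\eta>0$. We put
$$dx:=\frac{d\vol_g}{\Vol_{g_0}(M)},\qquad\cG:=1-\frac{\ELiou(g)^2}{h^2}>0 .$$

We recall the construction of \cite{BCG}. For $x\in\widetilde N$ let
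$$\rho(x,\theta)=\int_{\widetilde N}e^{-hd_g(x,z)}P(\tilde f(z),\theta)\,dz,\qquad\bar\rho(x)=\int\rho(x,\theta)d\theta,\qquad d\sigma_x=\frac{\rho(x,\theta)}{\bar\rho(x)}d\theta .$$
By \eqref{scale}, $\bar\rho$ is finite. For almost every $\theta$, the function $\rho(\cdot,\theta)$ is finite and $C^1$, and $Z:=h^{-1}\nabla_x\log\rho$ satisfies $|Z|\leq1$. The barycenter $F(x)$ is the unique point such that
\begin{equation}\label{bar}
\int v(F(x),\theta)\,d\sigma_x(\theta)=0 .
\end{equation}
The map $F$ is $C^1$ and equivariant, and it descends to a map $N\to M$ homotopic to $f$. We regard $\sigma_x$ as a measure on $S_{F(x)}M$ and define
\begin{align*}
L&=dF_x,& J&=\det L,& E&=I-LL^T,\qquad e=\tfrac1n\tr E,\\
B&=n\!\int\! v\otimes v\,d\sigma_x-I,&\Xi&=B-\Lambda B,&\alpha&=Z-L^Tv,\\
\bar\alpha&=\int\alpha\,d\sigma_x,& q&=\int\big(1-|Z|^2+|\alpha|^2\big)d\sigma_x.&&
\end{align*}
Note that $q\geq\int|\alpha|^2d\sigma_x$. By \eqref{bar}, $\bar\alpha=h^{-1}\nabla\log\bar\rho$. Since $F$ has degree one, $\int_N(1-J)dx=\eta$.

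Differentiating \eqref{bar} and using \eqref{poisson} and \eqref{UA}, we get
\begin{equation}\label{dF}
(I+\Lambda B)L=n\int v\otimes Z\,d\sigma_x,\qquad\text{that is,}\qquad n\int v\otimes\alpha\,d\sigma_x=-\Xi L .
\end{equation}
Expanding $|Z|^2=|L^Tv+\alpha|^2$ gives
\begin{equation}\label{eik}
E(v,v)=2\langle L\alpha,v\rangle+1-|Z|^2+|\alpha|^2 .
\end{equation}
Integrate this against $\sigma_x$ and use \eqref{dF}. As $B$ and $\Xi$ are trace-free, we obtain the \emph{energy identity}
\begin{equation}\label{energy}
1-\tfrac1n|L|^2=e=q+\tfrac1n\langle2\Xi-B,E\rangle .
\end{equation}

\begin{lemm}[Pointwise estimates]\label{point}
One has $|J|\leq1$ and $|B|^2\leq C(1-|J|)$. At a point where $|B|\leq1/2$,
$$|L|\leq C,\qquad|E|^2+|e|+q\leq C(1-|J|),\qquad|\cof L-L|^2\leq C(1-J).$$
If moreover $\int T(v,v)^2d\sigma_x\geq|T|^2/(n(n+2))$ for every symmetric $T$, then $1-|J|\leq Cq$.
\end{lemm}
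\begin{proof}
By \eqref{dF}, $L=(I+\Lambda B)^{-1}(I+B)^{1/2}O$ with $O=n(I+B)^{-1/2}\int v\otimes Z\,d\sigma_x$. The components of $\sqrt n(I+B)^{-1/2}v$ are orthonormal in $L^2(\sigma_x)$, so Bessel's inequality gives $|O|^2\leq n$. The eigenvalues $a_i$ of $OO^T$ therefore satisfy $\prod a_i\leq\prod a_ie^{1-a_i}$. Hence $|\det O|\leq1-c|OO^T-I|^2$. With \eqref{det}, this proves $|J|\leq1$ and
$$|B|^2+|OO^T-I|^2\leq C(1-|J|).$$

If $|B|\leq1/2$, then $|L|\leq C$ and $|E|\leq C(|B|+|OO^T-I|)$. The arithmetic-geometric mean inequality gives $e\leq1-|J|^{2/n}\leq1-|J|$, and \eqref{energy} then bounds $q$ and $|e|$. The estimate on $\cof L$ is trivial if $J<1/2$. Otherwise it follows from $\cof L=J(I-E)^{-1}L$.

Under the last assumption, \eqref{eik} gives $|E|^2\leq Cq$. By \eqref{dF}, $\Xi=-n\int v\otimes L\alpha\,d\sigma_x+\Xi E$, so $|B|^2\leq4|\Xi|^2\leq Cq$. Then \eqref{energy} gives $|e|\leq Cq$, and finally $1-|J|\leq1-\det(I-E)\leq ne+C|E|^2\leq Cq$.
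\end{proof}

\begin{lemm}[Integration by parts]\label{ibp}
For every smooth leafwise vector field $Y$ on $SM$,
\begin{equation}\label{star}
\int_N\!\int\Big(J\,\delta Y+h\big\langle(\cof L)(\alpha-\bar\alpha),Y\big\rangle\Big)d\sigma_x\,dx=0 ,
\end{equation}
where $Y$ and $\delta Y$ are evaluated at $(F(x),v)$.
\end{lemm}
\begin{proof}
The $(n-1)$-form $\int F^*(\iota_{Y(\cdot,\theta)}\vol_{g_0})\,d\sigma_x(\theta)$ descends to $N$, so its exterior derivative has integral zero. (Pullback by a $C^1$ map commutes with $d$ in the sense of distributions.) The logarithmic gradient of $\rho/\bar\rho$ is $h(L^Tv+\alpha-\bar\alpha)$. To conclude, use $\zeta\wedge F^*\iota_Y\vol_{g_0}=\langle(\cof L)\zeta,Y\rangle\vol_g$ and $(\cof L)L^T=JI$.
\end{proof}

\section{Proof of the main theorem}
We shall deduce Theorem \ref{main} from the following statement.

\begin{prop}\label{key}
There exist $c>0$ and $\eta_M>0$ such that $\cG\geq c\eta$ whenever $(N,g)$ has no conjugate points and satisfies \eqref{scale} with $\eta\leq\eta_M$.
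\end{prop}

\subsection{The linearized problem}
We first study the objects which will arise as limits of $(L\alpha,E)/\sqrt\eta$.

\begin{defi}
Let $\omega$ be an $L^2$ leafwise $1$-form on $SM$, and let $S$ be an $L^2$ trace-free symmetric $2$-tensor on $M$. The pair $(\omega,S)$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\omega$ is closed along the leaves, in the sense of distributions;
\item[(A2)] $\omega(v)=\frac12S(v,v)$;
\item[(A3)] $\bar\omega:=\int\omega\,dv$ is a gradient;
\item[(A4)] $\Xi_\omega:=-n\int v\otimes\omega\,dv$ is symmetric.
\end{itemize}
By {\rm(A2)}, $\Xi_\omega$ is trace-free. We set $B_\omega:=(1-\Lambda)^{-1}\Xi_\omega$ and
$$\cH(\omega,S):=\|\omega-Sv\|^2-\tfrac1n\langle B_\omega,S\rangle_{L^2}.$$
\end{defi}

\begin{prop}\label{lin}
Let $(\omega,S)$ be admissible.
\begin{enumerate}
\item $\cH(\omega,S)\geq\frac{11}{20n}\|S\|^2$ and $\cH(\omega,S)\geq\frac14\|\omega\|^2$.
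\item If $S$ is smooth, then $\Etop(g_0+\eps S)^2\leq h^2\big(1+\eps^2\cH(\omega,S)+o(\eps^2)\big)$ as $\eps\to0$.
\item $(\omega,S)$ is an $L^2$-limit of admissible pairs whose second component is smooth.
\end{enumerate}
\end{prop}

Part (2) is one half of a second variation formula of the kind found in \cite{Pol,Fla}. We prove it in the form we need.

\begin{proof}
\textbf{(1) Positivity.} Put $\zeta=\omega-\frac12Sv$ and
$$T_1=n\int v\otimes\zeta\,dv=-\Xi_\omega-\tfrac12S,\qquad T_2=B_\omega+T_1 .$$
Then $S=-2(T_2-\Lambda B_\omega)$. Bessel's inequality gives $\|T_1\|^2\leq n\|\zeta\|^2$, and Lemma \ref{Lam} gives $|\Lambda B_\omega|\leq\frac12(|T_1|+|T_2|)$. Expanding $\omega-Sv=\zeta-\frac12Sv$, we find
\begin{align*}
n\cH-\tfrac12\|S\|^2&=n\|\zeta\|^2-\langle T_2,S\rangle-\tfrac14\|S\|^2\\
&=n\|\zeta\|^2+\|T_2\|^2-\|\Lambda B_\omega\|^2\ \geq\ \tfrac12\big(n\|\zeta\|^2+\|T_2\|^2\big).
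\end{align*}
Since $|S|^2\leq(|T_1|+3|T_2|)^2\leq10(|T_1|^2+|T_2|^2)$, the last expression is at least $\frac1{20}\|S\|^2$. This is the first inequality. The second follows from $\|\omega\|^2\leq2\|\zeta\|^2+\frac1{2n}\|S\|^2$.

\textbf{(2) Identification of $\omega$.} Let $\varphi_t$ be the geodesic flow of $g_0$, and let $d^s$ be the leafwise differential. The function $\psi=\frac12S(v,v)$ has mean zero on every fiber. By exponential mixing \cite{Liv}, the integral $u=-\int_0^\infty\psi\circ\varphi_t\,dt$ converges as a distribution, and
$$\langle u,\psi\rangle=-\tfrac12\Var(\psi),\qquad\Var(\psi):=\int_{\mathbb R}\langle\psi\circ\varphi_t,\psi\rangle\,dt .$$
Moreover $d^su(v)=\psi$, while $d^su=-\int_0^\infty\varphi_t^*d^s\psi\,dt$ on $v^\perp$. Within a leaf, $d\varphi_t$ contracts $v^\perp$ by at least $e^{-t}$. So the last integral converges uniformly, together with its leafwise derivatives. Thus $d^su$ is H\"older continuous, and it is smooth and closed on every leaf.

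The $L^2$ form $\omega-d^su$ is closed and vanishes on $v$. By Cartan's formula it is flow-invariant, so its norm is at most $e^{-t}$ times itself. Hence $\omega=d^su$.

Consider the distributions $u_0=\int u\,dv$ and $u_1=\int uv\,dv$ on $M$. By \eqref{poisson},
$$\nabla u_0=\bar\omega+hu_1,\qquad\nabla u_1=\int v\otimes\omega\,dv+\int uA(v)\,dv .$$
The first identity and (A3) show that $u_1$ is a gradient. The trace of the second gives $\dv u_1=0$. Therefore $u_1=0$, and $n\int uA\,dv=\Xi_\omega$. By \eqref{UA}, this means that $B_\omega=h\int u\,(n\,v\otimes v-I)dv$. Hence $\langle B_\omega,S\rangle=2nh\langle u,\psi\rangle$, that is,
\begin{equation}\label{Hvar}
\cH(\omega,S)=\|\omega-Sv\|^2+h\Var(\psi).
\end{equation}

\textbf{The entropy bound.} Let $g_\eps=g_0+\eps S$ and $b=|\omega-Sv|^2$. By (A2), the leafwise closed form $\varpi=v+\eps\omega$ satisfies
$$|\varpi|_{g_\eps}^2=\langle(I+\eps S)^{-1}\varpi,\varpi\rangle=1+\eps^2b+O(\eps^3).$$
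Let $\gamma$ be a closed $g_0$-geodesic, and let $\gamma_\eps$ be the homotopic closed $g_\eps$-geodesic. Lift them to axes of the same element of $\Gamma$, with forward endpoint $\theta$. The form $\varpi(\cdot,\theta)$ is closed and invariant under this element, so it has the same integral over one period of either axis. Thus
$$\int_\gamma(1+\eps\psi)\leq\int_{\gamma_\eps}\Big(1+\tfrac{\eps^2}2b(\cdot,\theta)+O(\eps^3)\Big)ds_{g_\eps}.$$
By structural stability, the two axes are $o(1)$-close in $C^1$, uniformly in $\gamma$. As $b$ is continuous, we obtain
$$\ell_{g_\eps}(\gamma_\eps)\geq\int_\gamma a_\eps,\qquad a_\eps=1+\eps\psi-\tfrac{\eps^2}2b-o(\eps^2),$$
where the last term is a constant independent of $\gamma$.

If the topological pressure $\Pr(-sa_\eps)$ is negative, then $\sum_\gamma e^{-s\ell_{g_\eps}(\gamma_\eps)}$ converges, and so $\Etop(g_\eps)\leq s$. Since $\mu$ is the measure of maximal entropy, the second-order expansion of the pressure \cite{PP} gives, for $s=h(1+\tau\eps^2)$,
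$$\Pr(-sa_\eps)=h\eps^2\Big({-\tau}+\tfrac12\int b\,d\mu+\tfrac h2\Var(\psi)\Big)+o(\eps^2).$$
By \eqref{Hvar}, this is negative for small $\eps\neq0$ whenever $\tau>\cH/2$.

\textbf{(3) Approximation.} Let $K$ be the stabilizer in $G$ of a point. View $\omega$ and $S$ as equivariant vector-valued functions on $\Gamma\backslash G$. Conditions (A1)--(A4) are then expressed by left-invariant differential operators, averages over $K$ and constant linear maps. Decompose $L^2(\Gamma\backslash G)$ into irreducible representations. Let $\Pi_j$ be the orthogonal projections onto an exhausting sequence of finite partial sums, chosen stable under complex conjugation. They commute with $G$, so $(\Pi_j\omega,\Pi_jS)$ is admissible, and it converges to $(\omega,S)$. The components of $\Pi_jS$ are $K$-finite vectors in a finite sum of irreducible unitary representations, so they are smooth.
\end{proof}

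\subsection{Uniform estimates}
The following propagation argument is in the spirit of \cite{BCG,BBCG}.

\begin{lemm}\label{unif}
If $\eta$ is small enough in terms of $M$, then $\sup|B|\leq C_M\eta^{1/(n+2)}$. Moreover, balls of radius $r\leq r_M$ in $N$ have volume at least $cr^n$.
\end{lemm}
\begin{proof}
Differentiating the definition of $B$ gives $|\nabla B|\leq C(1+|L|)$. By Lemma \ref{point}, both $L$ and $\nabla B$ are therefore bounded by $C$ on $\{|B|\leq1/2\}$.

Suppose that $t:=|B(x)|\leq1/4$. If $r_M$ is small, then $|B|\leq1/2$ on the ball of radius $r_M$ around a lift of $x$, and $F$ sends this ball into a ball which embeds in $M$. By equivariance, the first ball embeds in $N$. Croke's bound then gives the volume estimate at $x$. Since $|B|\geq t/2$ on a ball of radius $c_Mt$, we get
$$t^{n+2}\leq C_M\int|B|^2dx\leq C_M\eta .$$
Thus $|B|$ takes no value in $(C_M\eta^{1/(n+2)},1/4]$. As $\min|B|^2\leq C\eta$ and $N$ is connected, the lemma follows.
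\end{proof}

From now on $\eta$ is small, so that $|B|\leq1/2$ everywhere. Put
$$m(y)=\#F^{-1}(y)-1\geq0,\qquad\eta^+=\int_N(1-|J|)dx .$$
The area formula gives
\begin{equation}\label{area}
F_*dx=(1+m)dy+F_*\big((1-|J|)dx\big),\qquad\eta=\int_Mm\,dy+\eta^+ .
\end{equation}
Let $N_1$ be the set of points $x$ such that $J(x)\geq1/2$ and $m(F(x))=0$. The set $\{J<1/2\}$ has measure at most $2\eta$. The rest of $N\setminus N_1$ has measure at most $2\int_{\{m\geq1\}}(1+m)dy\leq4\eta$. Hence
\begin{equation}\label{N1}
\int_{N\setminus N_1}dx\leq6\eta .
\end{equation}

\subsection{Controlling the folds}
We show that the multiplicity term in \eqref{area} is bounded by $\cG+\eta^+$. The first lemma is a form of Allard's constancy lemma, and we follow the method of \cite{All,DR}. Let $D_r$ be the Euclidean ball of radius $r$ centered at $0$.

\begin{lemm}\label{allard}
Let $m\geq0$ be an integer-valued function on $D_2\subset\mathbb R^n$. Assume that its average is at most $1$ on $D_2$ and lies in $[\frac14,\frac34]$ on $D_1$. Then there is $\xi\in C_c^\infty(D_2;\mathbb R^n)$ with $|\nabla\xi|\leq1$ and $\int m\dv\xi\geq c$.
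\end{lemm}
\begin{proof}
Otherwise, the Hahn--Banach and Riesz theorems give a sequence $m_j$ of such functions with $\nabla m_j=\dv\nu_j$ in $D_2$, where the $\nu_j$ are matrix-valued measures whose mass tends to $0$. A subsequence of $m_j$ converges weakly, as measures, to a constant $\kappa\in[\frac14,\frac34]$.

Let $\Delta^{-1}$ be the Newtonian potential. The distribution $w_j=m_j-\dv\dv\Delta^{-1}\nu_j$ is harmonic in $D_2$ and converges to $\kappa$ as a distribution, hence uniformly on $D_1$. The weak $(1,1)$ Calder\'on--Zygmund estimate, applied to mollifications of $\nu_j$, shows that $m_j-w_j\to0$ in measure on $D_1$. So $m_j\to\kappa$ in measure on $D_1$. This is impossible for integer-valued functions.
\end{proof}

\begin{lemm}\label{fold}
If $\eta$ is small enough in terms of $M$, then $\eta\leq C(\cG+\eta^+)$.
\end{lemm}
\begin{proof}
Let $y$ be a Lebesgue point of $m$ with $m(y)\geq1$, and let $r(y)$ be the largest radius for which $m$ has average $1/2$ on the ball $D(y,r(y))\subset M$. These radii tend to $0$ uniformly with $\eta$, and the average on every larger ball is at most $1/2$. By Vitali's lemma, there are disjoint balls $D(y_i,2r_i)$, with $r_i=r(y_i)$, such that the balls $D(y_i,10r_i)$ cover $\{m\geq1\}$ up to a null set. Consequently
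$$c\int m\,d\vol_{g_0}\leq\sum r_i^n\leq C\int m\,d\vol_{g_0}.$$
In normal coordinates at $y_i$ rescaled by $r_i$, the metric is $C^1$-close to the Euclidean one. Apply Lemma \ref{allard} in each ball, scale back, and add finitely many of the resulting fields. We obtain a smooth vector field $\xi$ on $M$ with
$$|\xi|+|\nabla\xi|\leq C,\qquad\int_{\supp\xi}dy\leq C\int m\,dy,\qquad\int m\dv\xi\,dy\geq c\int m\,dy .$$

For $0<t\leq1$, let $F_t(x)=\exp_{F(x)}(-t\xi(F(x)))$. The Jacobi equation and Lemma \ref{point} give
\begin{align*}
\tfrac1n|dF_t|^2&\leq1-e-\tfrac{2t}n\langle\nabla\xi\circ F,I-E\rangle+Ct^2\mathbf 1_{\supp\xi}\circ F\\
&\leq1-\tfrac{2t}n(\dv\xi)\circ F+Ct^2\mathbf 1_{\supp\xi}\circ F+C(1-|J|).
\end{align*}
Apply Lemma \ref{katok} to $F_t$ and $g'=g_0$. Using \eqref{area} and $\int\dv\xi\,dy=0$, we find
$$(1+\eta)\cG\geq(ct-Ct^2)\int m\,dy-C\eta^+ .$$
Choose $t$ small in terms of $n$, and use \eqref{area} once more.
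\end{proof}

\subsection{Passing to the limit}
Consider a sequence of manifolds $(N,g)$ without conjugate points, satisfying \eqref{scale}, with $\eps:=\sqrt\eta\to0$. We omit the index and pass to subsequences freely. By Lemma \ref{point},
\begin{equation}\label{bounds}
\int_N\big(|B|^2+|E|^2+|e|+q+|\cof L-L|^2\big)dx\leq C\eps^2 .
\end{equation}
By \eqref{area}, $F_*dx\to dy$ in total variation. For a function $a$ on $N$, or a section of a bundle pulled back by $F$, let $F_\#a$ be the density of $F_*(aJ\,dx)$ with respect to $dy$. Explicitly, $F_\#a(y)=\sum_{F(x)=y}\operatorname{sign}J(x)\,a(x)$ almost everywhere. In particular $(F_\#a)\circ F=a$ almost everywhere on $N_1$.

\begin{lemm}\label{equi}
For every $\phi\in C^\infty(SM)$, the function
$$a(x)=\int\phi(F(x),v)\,d\sigma_x-\int\phi(F(x),v)\,dv$$
tends to $0$ uniformly.
\end{lemm}
\begin{proof}
Let $\lambda$ be a weak limit of the images of $d\sigma_x\,dx$ in $SM$. By \eqref{star} and \eqref{bounds}, $\int\delta Y\,d\lambda=0$ for every $Y$. So $\lambda$ lifts to $P(y,\theta)\,dy\,d\tau(\theta)$ for some measure $\tau$ on $\partial\widetilde M$. The function $\int P(y,\theta)d\tau(\theta)$ is harmonic and $\Gamma$-invariant, hence equal to $1$. The Poisson transform is injective \cite{Hel}, so $d\tau=d\theta$ and $\lambda=\mu$. It follows that $F_\#a\to0$ in the sense of distributions.

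The functions $a$ are uniformly bounded and uniformly Lipschitz. For a vector field $\xi$ on $M$,
$$\int_MF_\#a\,\dv\xi\,dy=-\int_N\langle(\cof L)\nabla a,\xi\circ F\rangle\,dx ,$$
so $F_\#a$ is bounded in $BV(M)$. Thus $F_\#a\to0$ in $L^1$, and \eqref{N1} gives $\int_N|a|dx\to0$. The Lipschitz bound and the volume bound of Lemma \ref{unif} make this convergence uniform.
\end{proof}

Since $\int T(v,v)^2dv\geq2|T|^2/(n(n+2))$, the last assertion of Lemma \ref{point} eventually applies at every point. Hence
\begin{equation}\label{etaq}
\eta^+\leq C\int_Nq\,dx .
\end{equation}

We may assume that $\eps^{-2}\int q\,dx$ converges to a number $q_\infty$. By \eqref{bounds} and the Cauchy--Schwarz inequality, we may also assume that there are $S\in L^2(M)$ and $\omega\in L^2(SM)$ such that, for all smooth $\chi$ and $Y$,
\begin{equation}\label{weak}
\frac1\eps\int_N\langle E,\chi\circ F\rangle dx\to\langle S,\chi\rangle_{L^2},\qquad\frac1\eps\int_N\!\int\langle L\alpha,Y\rangle d\sigma_xdx\to\langle\omega,Y\rangle_{L^2}.
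\end{equation}
As $\int\!\int|L^TY|^2d\sigma_xdx\to\|Y\|^2$, we have $\|\omega\|^2\leq q_\infty$. By \eqref{bounds}, the second limit is unchanged if $L$ is replaced by $\cof L$.

\begin{lemm}\label{adm}
The pair $(\omega,S)$ is admissible. Moreover $\Xi/\eps$ converges to $\Xi_\omega$ in the sense of the first limit in \eqref{weak}.
\end{lemm}
\begin{proof}
Since $\int|e|dx=O(\eps^2)$, the tensor $S$ is trace-free. Multiply \eqref{eik} by $\phi(F(x),v)/\eps$ and integrate against $d\sigma_xdx$. By Lemma \ref{equi} and \eqref{bounds}, the limit is (A2). By \eqref{dF}, $n\int v\otimes L\alpha\,d\sigma_x=-\Xi+\Xi E$, and $\int|\Xi E|dx=O(\eps^2)$. This gives the convergence of $\Xi/\eps$, and (A4).

If $\xi$ is a smooth divergence-free field on $M$, then $\int_Nd\log\bar\rho\wedge F^*\iota_\xi\vol_{g_0}=0$. In other words $\int\langle(\cof L)\bar\alpha,\xi\circ F\rangle dx=0$. In the limit, $\bar\omega$ is orthogonal to every such $\xi$, which is (A3).

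Finally, let $\beta$ be a smooth leafwise $(n-2)$-form on $SM$, and define $Y$ by $\iota_Y\vol_{g_0}=P^{-1}d^s(P\beta)=d^s\beta+hv\wedge\beta$. Then $\delta Y=0$. Divide \eqref{star} by $\eps$ and use Lemma \ref{equi} to get $\langle\omega-\bar\omega,Y\rangle_{L^2}=0$. This says that $\omega-\bar\omega$ is leafwise closed. Together with (A3), it gives (A1).
\end{proof}

The identity \eqref{energy} contains the product of $\Xi$ with $E$, so weak convergence is not enough.

\begin{lemm}[Compactness]\label{strong}
One has $\eps^{-2}\int_N\langle2\Xi-B,E\rangle dx\to\langle2\Xi_\omega-B_\omega,S\rangle_{L^2}$.
\end{lemm}
\begin{proof}
Let $\chi^{ijk}$ be a smooth tensor on $M$, antisymmetric in $i,j$, and put $Y^i=\chi^{ijk}A_{jk}(v)$, with summation over repeated indices. By \eqref{poisson},
$$\delta Y=(\nabla_i\chi^{ijk})A_{jk}+(hP)^{-1}\chi^{ijk}\nabla_i\nabla_j\nabla_kP .$$
By the Ricci identity, the second term is a contraction of $\chi$, the curvature tensor and $\nabla P/(hP)=v$. It is thus linear in $v$, and by \eqref{bar} its integral against $\sigma_x$ vanishes. Since $\int A\,d\sigma_x=\frac hn\Xi$, identity \eqref{star} and Lemma \ref{point} give
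$$\Big|\int_M(\nabla_i\chi^{ijk})(F_\#\Xi)_{jk}\,dy\Big|\leq C\int_N|\chi\circ F|\sqrt{1-J}\,dx .$$
So the Codazzi derivative $d^\nabla F_\#\Xi$ is a measure dominated by $CF_*(\sqrt{1-J}\,dx)$. Split $N$ into $N_1$ and its complement, and use \eqref{N1}. This writes $d^\nabla F_\#\Xi$ as the sum of a section of $L^2$-norm $O(\eps)$ and a measure of mass $O(\eps^2)$. Also $\|F_\#\Xi\|_{L^1}=O(\eps)$.

The symbol of $d^\nabla$ is injective on trace-free symmetric tensors. Indeed, $\zeta\wedge T=0$ forces $T$ to be a multiple of $\zeta\otimes\zeta$. Hence $d^\nabla$ has a left parametrix of order $-1$ with smoothing remainder. This parametrix is compact on $L^2$. Its kernel is $O(\operatorname{dist}^{1-n})$, so it maps finite measures boundedly to $L^1$. Along a subsequence we can therefore write
$$W:=\eps^{-1}F_\#\Xi=W_1+\eps W_2,\qquad W_1\to W_\infty\ \text{in }L^2,\qquad\|W_2\|_{L^1}=O(1).$$

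Let $t=\max(\sup|\Xi|,\sqrt\eps)$, which tends to $0$ by Lemma \ref{unif}. On $F(N_1)$ we have $|W|\leq t/\eps$. At the points of $F(N_1)$ where $|W_1|\leq t/\eps$, this gives $|W-W_1|^2\leq2t|W_2|$. The remaining points of $F(N_1)$ form a set whose measure tends to $0$, and there $|W-W_1|\leq2|W_1|$. Thus $\int_{F(N_1)}|W-W_\infty|^2dy\to0$. Moreover $\eps^{-2}\int_{N\setminus N_1}|\Xi|^2dx\leq6t^2\to0$. For every smooth $\chi$, we conclude that
$$\limsup\int_N|\eps^{-1}\Xi-\chi\circ F|^2dx\leq2\|W_\infty-\chi\|^2 .$$
By Lemma \ref{adm}, $W_\infty=\Xi_\omega$. To finish, approximate $\Xi_\omega$ by smooth $\chi$, and use \eqref{bounds}, \eqref{weak} and $B=(1-\Lambda)^{-1}\Xi$.
\end{proof}

\subsection{The stability estimates}\label{concl}
\begin{proof}[Proof of Proposition \ref{key}]
Take a sequence as above and write $\cH=\cH(\omega,S)$. By definition, $\frac1n\langle\Xi_\omega,S\rangle=-\langle\omega,Sv\rangle$. The energy identity \eqref{energy} and Lemma \ref{strong} then give
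\begin{equation}\label{elim}
\frac1{\eps^2}\int_Ne\,dx\to q_\infty-2\langle\omega,Sv\rangle-\tfrac1n\langle B_\omega,S\rangle=q_\infty-\|\omega\|^2+\cH-\tfrac1n\|S\|^2 .
\end{equation}

Let $(\omega',T)$ be an admissible pair with $T$ smooth, and let $g'=g_0+\eps T$. As $T$ is trace-free,
$$\tfrac1n|dF|_{g,g'}^2=1-e-\tfrac\eps n\langle T\circ F,E\rangle .$$
Combining Lemma \ref{katok}, Proposition \ref{lin}(2), \eqref{weak} and \eqref{elim}, we obtain
$$\liminf\frac{\cG}{\eps^2}\geq q_\infty-\|\omega\|^2+\cH-\tfrac1n\|S\|^2+\tfrac1n\langle T,S\rangle-\cH(\omega',T).$$
By Proposition \ref{lin}(3), we may let $(\omega',T)$ tend to $\frac{10}{11}(\omega,S)$. Proposition \ref{lin}(1) now yields
\begin{align*}
\liminf\frac{\cG}{\eps^2}&\geq q_\infty-\|\omega\|^2+\frac{21}{121}\cH-\frac1{11n}\|S\|^2\\
&\geq q_\infty-\|\omega\|^2+\frac{\cH}{121}\ \geq\ \frac{q_\infty}{484},
\end{align*}
where the last step also uses $q_\infty\geq\|\omega\|^2$.

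With \eqref{etaq}, this gives $\eta^+\leq C\cG+o(\eta)$. Lemma \ref{fold} then gives $\eta\leq C\cG+o(\eta)$, where $C$ depends only on $n$. So every sequence with $\eta\to0$ has a subsequence along which $\liminf\cG/\eta\geq1/C$. The proposition follows with $c=1/(2C)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{stab}]
Write $\Etop(g)=\lambda h$, so that $1\leq\lambda\leq1+\eps_0$. If $\lambda=1$, then $f$ is homotopic to an isometry by \cite{BCG,Ru}, and there is nothing to prove.

Suppose that $\lambda>1$, and let $\lambda<\lambda'\leq2\lambda-1$. The metric $\lambda'^2g$ satisfies \eqref{scale} with $\eta=\lambda'^n-1\leq C(\lambda-1)$. If $\eps_0$ is small, Proposition \ref{key} gives $\ELiou(g)^2\leq\lambda'^2h^2(1-c\eta)$. Letting $\lambda'\to\lambda$, we obtain
$$\Phi(g)\geq\tfrac c2\lambda h(\lambda^n-1)\geq\tfrac{cn}2\big(\Etop(g)-h\big),$$
which is \eqref{gap}. In particular $\Phi(g)>0$.

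For Theorem \ref{stab}, let $F$ be the barycenter map of $\lambda'^2g$. With respect to $\lambda'^2g$, the tensor $F^*g_0-\lambda'^2g$ has norm $|E|$ and trace $-ne$. The estimate follows from \eqref{bounds} and $\lambda'^2-1\leq C(\lambda-1)$.
\end{proof}

\section{Solenoidal injectivity}
\subsection{Positivity of the Hessian}
\begin{proof}[Proof of Theorem \ref{hess}]
In this proof, implicit constants in $O(\cdot)$ may depend on $S\neq0$. Let $g_t$ be the multiple of $g_0+tS$ which has the volume of $g_0$. Since $\int\tr S=0$, the scaling factor is $1+O(t^2)$. The function $t\mapsto\Phi(g_t)$ is smooth \cite{Con} and has a zero minimum at $0$, so it is $O(t^2)$. Let $F_t$ be the map of Theorem \ref{stab} homotopic to the identity, and let $R_t=F_t^*g_0-g_t$. Then $\|R_t\|_{L^2}=O(t)$ and $\int\tr_{g_0}R_t\,dy=O(t^2)$.

Write the equivariant lift of $F_t$ as $y\mapsto\exp_y\xi(y)$, where $\xi$ is a $C^1$ vector field on $M$. The squared norm of a Jacobi field is convex, so $F_t^*g_0\geq g_0+\mathcal L_\xi g_0$. For small $\tau>0$, the tensors $g_0\pm\tau S$ are positive and divergence-free. Pairing the last inequality with them gives
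$$\tau\,\big|\langle F_t^*g_0-g_0,S\rangle_{L^2}\big|\leq\int_M\tr_{g_0}(F_t^*g_0-g_0)\,dy=O(t^2).$$
Since $F_t^*g_0-g_0=tS+R_t+O(t^2)$, it follows that $\|R_t\|_{L^2}\geq|t|\,\|S\|_{L^2}-O(t^2)$. Theorem \ref{stab} now gives
$$t^2\|S\|_{L^2}^2-o(t^2)\leq C_n\big(\Etop(g_t)-h\big)\leq\frac{C_n}{c_n}\Phi(g_t).$$
As $\Phi(g_t)=(1+O(t^2))\Phi(g_0+tS)$, the theorem follows.
\end{proof}

\subsection{The operator $Q$}
We recall what we need from \cite[Theorems 2 and 5]{Hum}. There is a second-order differential operator $Q$, from symmetric $2$-tensors to symmetric $4$-tensors, such that for every divergence-free $S$,
$$\frac{d^2}{dt^2}\Big|_{t=0}\Phi(g_0+tS)=\Var(\pi_4^*QS).$$
Here $\pi_4^*T(y,v)=T_y(v,v,v,v)$, the variance is that of the centered function, and $\pi_4^*Qg_0=h/2$.\footnote{We take $Q$ from the general expression for $V(S)$ in the proof of \cite[Theorem 5]{Hum}. In the arXiv version, the octonionic specialization omits its term $-\frac12\pi_2^*S$. That term has order zero and plays no role in the ellipticity of $Q$.} Let $\Pi$ be the orthogonal projection onto divergence-free tensors. Conjecture 3 of \cite{Hum} states that $\Pi Q$ is injective on divergence-free tensors, and \cite[Theorem 2]{Hum} shows that this injectivity implies the estimate of Corollary \ref{sol}.

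\begin{proof}[Proof of Corollary \ref{sol}]
Let $S$ be smooth and divergence-free, with $\Pi QS=0$. Then $QS$ is a symmetrized covariant derivative, so $\pi_4^*QS$ is a coboundary for the geodesic flow. Its mean and its variance both vanish.

Write $S=S'+ag_0$ with $a\in\mathbb R$ and $\int\tr S'=0$. Since $\pi_4^*Qg_0$ is constant, $\Var(\pi_4^*QS')=0$. Theorem \ref{hess} gives $S'=0$. The mean of $\pi_4^*QS$ is then $ah/2$, so $a=0$ and $S=0$.
\end{proof}

\end{document}
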